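\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Blow-up for the defocusing 2D half-wave equation]
{Blow-up for the defocusing 2D half-wave equation just above the energy-critical power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing half-wave equation $i\partial_tu-|D_x|u=u|u|^{p-1}$ on $\R^2$ has solutions that blow up in finite time, for every $p>3$ close enough to the energy-critical power $3$. The initial data are smooth and compactly supported, with arbitrarily small mass and energy. The singularity is self-similar: a thin ring, whose cross section is close to the soliton of the cubic Szeg\H o equation, collapses slightly faster than linear waves travel. The same result holds for the semirelativistic NLS.
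\end{abstract}
\maketitle

The purpose of this paper is to show that the defocusing half-wave equation in the plane develops singularities from smooth data, for all powers slightly larger than the energy-critical one. We consider the Cauchy problem
\begin{equation}\label{HW}
\begin{cases}
i\partial_t u-|D_x|u=u|u|^{p-1},\quad (t,x)\in\R\times\R^2,\\
u(0)=\varphi,
\end{cases}
\end{equation}
where $|D_x|=\sqrt{-\Delta}$. The flow preserves the $L^2$ norm and the positive energy
$$E(u)=\frac12\int||D_x|^{\frac12}u|^2\,dx+\frac1{p+1}\int|u|^{p+1}\,dx,$$
so every solution is bounded in $H^{1/2}$. We set $a=\frac1{p-1}$. The scaling $u\mapsto \ell^au(\ell t,\ell x)$ preserves the equation, and it preserves the energy exactly when $p=3$.

Whether an $H^{1/2}$ bound is enough to continue a solution is the basic question of the global theory. On the line the answer is positive for the cubic equation, by the technique of Br\'ezis and Gallou\"et \cite{BG} (see \cite{KLR}), and for the quartic equation, by the modified energy of Ozawa and Visciglia \cite{OV}. For radial solutions on $\R^n$, Bellazzini, Georgiev and Visciglia \cite{BGV} built a local theory in $H^1$ for all energy-subcritical powers, and globalized it by a Br\'ezis--Gallou\"et argument for $p<1+\frac2n$; see also \cite{HW}. Blow-up is known for the focusing sign (see \cite{KLR}, \cite{GL}), where the $H^{1/2}$ norm itself diverges. For the defocusing sign we only know of results on the growth of norms over long or infinite times, such as \cite{GG}, \cite{P3}, \cite{Ch1}, \cite{Ch2}.

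There has been much recent progress on blow-up for other defocusing energy-supercritical equations. Tao \cite{T1}, \cite{T2} treated wave and Schr\"odinger systems with specially designed potentials. For scalar equations with a power nonlinearity the first examples are due to Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, who used imploding compressible fluids. Among the later works we mention \cite{BCGS}, \cite{O} for NLS and \cite{SWZ}, \cite{BC}, \cite{CIP}, \cite{SWZ2} for the wave equation. As far as we know, none of these constructions for scalar equations reaches powers arbitrarily close to the energy-critical one. The mechanism described below is different, and it works precisely in that regime.

\medskip

Let $X=\dot H^{2/3}(\R^2)\cap\dot H^2(\R^2)$ be the completion of $C_c^\infty(\R^2)$ for the norm
$$\|u\|_X^2=\|u\|_{\dot H^{2/3}}^2+\|u\|_{\dot H^2}^2 .$$
It embeds in $W^{1,6}\cap L^\infty$. Its radial part is denoted by $X_{rad}$. On the line we write $D_y=-i\partial_y$ and we let $\Pi$ be the projection on positive frequencies. The traveling wave of the cubic Szeg\H o equation (see \cite{P1}) is
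\begin{equation}\label{Q0}
Q_0(y)=\frac1{y+i/2},\qquad D_yQ_0+Q_0=\Pi(|Q_0|^2Q_0).
\end{equation}
We first construct an exact self-similar solution.

\begin{thm}\label{profile}
There is $p_0\in(3,\frac72)$ such that for every $p\in(3,p_0)$ there are $\kappa>0$ and $W\in X_{rad}\setminus\{0\}$ for which
\begin{equation}\label{ustar}
u_*(t,x)=(1-t)^{-a+i\kappa}\,W\Big(\frac{x}{1-t}\Big),\qquad t<1,
\end{equation}
solves the equation in \eqref{HW}. Moreover there are $r_0,\lambda$ such that, as $p\downarrow3$,
$$\kappa\sim\frac1{\pi(p-3)},\qquad r_0-1\sim p-3,\qquad \lambda\sim\pi(p-3)^2,$$
$$\sup_{x\in\R^2}\Big|\kappa^{-a}W(x)-Q_0\Big(\frac{r_0-|x|}{\lambda}\Big)\Big|\to0 .$$
\end{thm}

Since $r_0>1$, the ring on which $u_*$ concentrates lies outside the backward light cone of the singular point. This is possible because $|D_x|$ is nonlocal.

Elements of $X$ need not have finite mass or energy. Our main result says that the same singularity arises from data in $C_c^\infty$. We prove it for the more general problem
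\begin{equation}\label{SR}
\begin{cases}
i\partial_tu-\sqrt{m^2-\Delta}\,u=u\,(\mu^2+|u|^2)^{\frac{p-1}2},\quad (t,x)\in\R\times\R^2,\\
u(0)=\varphi,
\end{cases}
\end{equation}
with $m,\mu\geq0$. It contains \eqref{HW} and the semirelativistic NLS. For $p>3$ and $\varphi\in H^2(\R^2)$ a contraction argument gives a unique maximal solution $u\in\mathcal C([0,T_{max});H^2(\R^2))$, which continues as long as it is bounded in $L^\infty$. If $\mu>0$ the nonlinearity is real analytic, and data in $C_c^\infty$ give solutions that are $C^\infty$ for $t<T_{max}$.

\begin{thm}\label{blowup}
Let $p\in(3,p_0)$, let $\kappa,W$ be as in Theorem \ref{profile}, and let $m,\mu\geq0$, $\varepsilon>0$. There is a radial $\varphi\in C_c^\infty(\R^2)$ with $\|\varphi\|_{H^{1/2}}+\|\varphi\|_{L^{p+1}}<\varepsilon$ such that the solution of \eqref{SR} has $T=T_{max}<\varepsilon$ and
\begin{equation}\label{conv}
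(T-t)^{a-i\kappa}\,u\big(t,(T-t)\,\cdot\,\big)\to W\quad\hbox{in $X$ as }t\uparrow T .
\end{equation}
In particular $\|u(t)\|_{L^\infty}\sim\|W\|_{L^\infty}(T-t)^{-a}$ and $\|\nabla u(t)\|_{L^2}\sim\|\nabla W\|_{L^2}(T-t)^{-a}$.
\end{thm}

By conservation of mass and energy we deduce that, for these powers, the continuation criterion of \cite{OV} has no planar analogue, even for small radial solutions.

\begin{cor}\label{criterion}
For every $p\in(3,p_0)$ and $\varepsilon>0$ there is a radial $\varphi\in C_c^\infty(\R^2)$ such that the solution of \eqref{HW} satisfies $T_{max}<\infty$ and $\sup_{[0,T_{max})}\|u(t)\|_{H^{1/2}}<\varepsilon$.
\end{cor}

The proof is perturbative in $p-3$. It gives no explicit value of $p_0$, so it does not decide the quartic equation on $\R^2$. It also says nothing about large powers on the line.

Here is the formal picture behind the construction. A thin incoming ring obeys, to leading order, the Szeg\H o equation in the radial variable (compare \cite{GG}, \cite{P3}). A Szeg\H o soliton of amplitude $A$ and width $\ell$ moves with speed $1+A^2\ell$. Since $\int|Q_0|^2Q_0\,dy\neq0$, it also emits an outgoing wave of much lower frequency, which removes mass but little energy. The soliton therefore narrows, according to $\dot\ell=-\pi A^4\ell^2$. At radius $r$ the quantity $A^2r$ is nearly constant, and so $\ell$ can stay proportional to $r$. Finally, self-similarity requires the energy of the ring to decay like $r^{1-2a}$. The small loss of energy by radiation provides this decay when $1-2a$ is small and positive. These two balances appear in Proposition \ref{flux}.

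Several ideas come from earlier work. Self-similar profiles that bifurcate from a soliton at the mass-critical power, with a parameter selected by radiation, are known for focusing equations (\cite{MRS}, \cite{K}, \cite{BMR}), and so are collapsing rings with a one-dimensional soliton as cross section \cite{MRS2}. That damping can drive the Szeg\H o flow to high frequencies was found in \cite{GG2}. The nondegeneracy of $Q_0$ is known (\cite{P2}, \cite{GLPR}), and we include a short proof. Passing from a profile to localized data by correcting finitely many unstable directions is the strategy of \cite{CRS}, \cite{MRRS}, among others.

\medskip

Our basic tool is the operator
\begin{equation}\label{G}
Gf(x)=-i\kappa\int_0^1\theta^{a-1-i\kappa}\big(e^{-i(1-\theta)|D_x|}f\big)(\theta x)\,d\theta .
\end{equation}
By Minkowski's inequality,
\begin{equation}\label{Gbound}
\|Gf\|_{\dot H^s}\leq\frac{\kappa}{s+a-1}\|f\|_{\dot H^s},\qquad s>1-a .
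\end{equation}
Put $N(z)=z|z|^{p-1}$ and $W=\kappa^aQ$, with $Q\in X$. After the substitution $1-t'=(1-t)/\theta$, the Duhamel formula $u_*(t)=-i\int_{-\infty}^te^{-i(t-t')|D_x|}N(u_*(t'))\,dt'$ becomes
\begin{equation}\label{fixed}
Q=GN(Q).
\end{equation}
This is the equation that we shall solve.

\section{The linear problem}

In this section and the next we write $\delta=p-3$, $\sigma=\frac12-a$, $\jp y=(1+y^2)^{1/2}$ and $r=|x|$. Given two parameters $(k,b)\in[\frac1{10},1]^2$, we set
$$\kappa=\frac k\delta,\qquad\lambda=\frac b{\kappa^2},\qquad r_0=1+\kappa\lambda,\qquad y=\frac{r_0-r}\lambda .$$
Radial functions are regarded as functions of $x$, $r$ or $y$. We always take $\delta>0$ small. Implicit constants, and terms $o(1)$ as $\delta\to0$, are uniform in $(k,b)$. Note that
\begin{equation}\label{sigma}
\kappa\sigma=\tfrac k4+o(1),\qquad\kappa^\sigma=1+o(1).
\end{equation}
Fix a real $\chi_0\in C_c^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$, and let
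$$\chi(y)=\chi_0(4y/\kappa),\qquad\tilde\chi(y)=\chi_0(2y/\kappa),$$
so that $\chi\tilde\chi=\chi$. Let $Y$ be the real Hilbert space of functions $F:\R\to\C$ with
$$\|F\|_Y^2=\sum_{j\leq2}\|\jp y^{2+j}F^{(j)}\|_{L^2(\R)}^2<\infty .$$
This norm controls $\|\jp yF\|_{L^1}$ and $\|F\|_{W^{2,1}}$. Finally we put
$$(f,g)=\Re\int_\R f\bar g\,dy,\qquad R=(1+D_y)^{-1}\Pi,$$
$$F_0=|Q_0|^2Q_0,\qquad\mathcal Vv=2|Q_0|^2v+Q_0^2\bar v .$$
Then $F_0\in Y$ and $RF_0=Q_0$. By residues,
\begin{equation}\label{F0hat}
\int_\R e^{-iy\eta}F_0(y)\,dy=-2\pi i\,(1+\eta)e^{-\eta/2},\qquad\eta\geq0 .
\end{equation}

\begin{lem}\label{symbol}
Let $\gamma\in\{0,\frac34\}$. Let $\Sigma(\eta,y,y')$ be smooth for $\eta\neq0$, $y$ in an interval and $y'\in\R$, with
$$|(\eta\partial_\eta)^n\partial_y^j\partial_{y'}^l\Sigma|\lesssim\jp y^{-j}\jp{y'}^{1-l}\min(|\eta|^{-\gamma},|\eta|^{-3/4}),\qquad n\leq4,\ \ j,l\leq2 .$$
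Then $\operatorname{Op}(\Sigma)F(y)=\frac1{2\pi}\iint e^{i(y-y')\eta}\,\Sigma\,F(y')\,dy'd\eta$ satisfies
$$|\partial_y^j\operatorname{Op}(\Sigma)F(y)|\lesssim\jp y^{\gamma-1-j}\|F\|_Y,\qquad j\leq2 .$$
In particular, since $R=\operatorname{Op}(\Sigma_0)$ with $\Sigma_0=\mathbf 1_{\eta>0}(1+\eta)^{-1}$,
\begin{equation}\label{Rbound}
|\partial_y^jRF(y)|\lesssim\jp y^{-1-j}\|F\|_Y,\qquad j\leq2 .
\end{equation}
\end{lem}

\begin{proof}
Let $K(z,y,y')=\frac1{2\pi}\int e^{iz\eta}\Sigma\,d\eta$ and $\omega(z)=\min(|z|^{\gamma-1},|z|^{-1/4})$. A dyadic decomposition in $\eta$ and integration by parts give
$$|\partial_z^n\partial_y^j\partial_{y'}^lK|\lesssim\jp y^{-j}\jp{y'}^{1-l}|z|^{-n}\omega(z),\qquad n,j,l\leq2 .$$
To estimate at a point $y_0$, split $F=F_1+F_2$ with $F_1=\chi_0(2(y'-y_0)/\jp{y_0})F$. On the support of $F_2$ we have $|y_0-y'|\geq\jp{y_0}/4$. Differentiating the kernel, we bound its contribution by $C\jp{y_0}^{\gamma-1-j}\|\jp{y'}F\|_{L^1}$. On the support of $F_1$ we have $\jp{y'}\simeq\jp{y_0}$. We write its contribution as $\int K(z,y,y-z)F_1(y-z)\,dz$ and differentiate under the integral. The Cauchy--Schwarz inequality gives the bound
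$$C\jp{y_0}^{-1-j}\|\omega\|_{L^2(|z|\leq\jp{y_0})}\|F\|_Y\lesssim\jp{y_0}^{\gamma-1-j}\|F\|_Y .\qedhere$$
\end{proof}

Let $e_1=iQ_0$ and $e_2=Q_0'$. Fix $Z_1,Z_2\in C_c^\infty(\R)$ such that the matrix $(Z_j,e_l)$ is the identity.

\begin{lem}\label{inverse}
There is a bounded real-linear operator $\mathcal S$ on $Y$ such that
$$(1-\mathcal VR)\,\mathcal SH=H-(H,e_1)Z_1-(H,e_2)Z_2,\qquad H\in Y .$$
\end{lem}

\begin{proof}
Let $L^2_+$ be the range of $\Pi$ and $H^1_+=H^1\cap L^2_+$. The operator $L=1+D_y-\Pi\mathcal V$ on $H^1_+$ is symmetric for $(\cdot,\cdot)$. Applying a phase rotation, a translation and a dilation to \eqref{Q0} and differentiating, we get
$$Le_1=Le_2=0,\qquad L(yQ_0'+\tfrac12Q_0)=-Q_0 .$$
Also $LQ_0=-2(1+D_y)Q_0$. So the range of $L$ contains $Q_0$ and $D_yQ_0=iQ_0^2$.

Next let $\Theta=Q_0/\bar Q_0=\frac{y-i/2}{y+i/2}$, so that $D_y\Theta=|Q_0|^2\Theta$. If $v=\Theta^2g$ with $g\in H^1_+$, then $|Q_0|^2v=Q_0^2\Theta g\in L^2_+$ and $\Pi(Q_0^2\bar v)=\Pi(\bar Q_0^2\bar g)=0$. Hence
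$$L(\Theta^2g)=\Theta^2(1+D_y)g,$$
and the range of $L$ contains $\Theta^2L^2_+$. This is the space of Hardy functions with a double zero at $i/2$. Its orthogonal complement in $L^2_+$ is the complex span of $Q_0$ and $Q_0^2$. The kernel of $L$ is orthogonal to its range, so it has real dimension two.

The operator $\mathcal VR$ is compact on $Y$. Indeed it maps bounded sets to bounded sets of $H^3$, and $|\partial_y^j\mathcal VRF|\lesssim\jp y^{-3-j}\|F\|_Y$ for $j\leq2$ by \eqref{Rbound}. Thus $1-\mathcal VR$ is Fredholm of index zero. Its kernel is mapped injectively into $\ker L$ by $R$, so its range has codimension at most two. On the other hand
$$(F-\mathcal VRF,e_j)=(F,e_j-R\mathcal Ve_j)=0 .$$
The range is therefore exactly $\{H:(H,e_1)=(H,e_2)=0\}$, and the lemma follows.
\end{proof}

The bound \eqref{Gbound} loses a factor $\kappa$. The next result shows that there is no such loss for sources supported near the ring.

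\begin{prop}\label{linear}
Let $F\in Y$, let $f=\chi F$, seen as a radial function on $\R^2$, and let $q=Gf$. Let $\Omega=\{x\in\R^2:|y|\geq\kappa/8\}$. Then for $j\leq2$
\begin{align}
|\partial_y^j(q-RF)|&\lesssim\kappa^{-3/4}\jp y^{-1/4-j}\|F\|_Y\quad\hbox{for }|y|\leq\kappa/2,\label{inner}\\
\|\nabla^jq\|_{L^6(\Omega)}+\|\nabla^jq\|_{L^\infty(\Omega)}&\lesssim\kappa^{j-1}\|F\|_Y .\label{outer}
\end{align}
\end{prop}

\begin{proof}
We may assume $\|F\|_Y\leq1$. The Fourier transform of a radial function is $\hat g(\rho)=\int_0^\infty J_0(r\rho)g(r)\,r\,dr$, and \eqref{G} reads
\begin{equation}\label{Ghat}
\rho^{2-a+i\kappa}e^{-i\rho}\,\widehat{Gf}(\rho)=-i\kappa\int_\rho^\infty s^{1-a+i\kappa}e^{-is}\hat f(s)\,ds .
\end{equation}
In other words $\hat q$ is the unique solution of
\begin{equation}\label{ode}
\mathcal L\hat q:=\Big(1-\frac\rho\kappa\Big)\hat q-\frac i\kappa(2-a+\rho\partial_\rho)\hat q=\hat f,\qquad\lim_{\rho\to\infty}\rho^{2-a}\hat q(\rho)=0 .
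\end{equation}

\smallskip
\noindent{\em Step 1: decomposition of $q$.} By the classical asymptotics of Bessel functions we can write $J_0(z)=e^{iz}h_+(z)+e^{-iz}h_-(z)$, where $h_\pm$ are smooth on $[0,\infty)$ and, for every $n$,
\begin{equation}\label{bessel}
|(z\partial_z)^nh_\pm|\lesssim\jp z^{-1/2},\qquad\Big|(z\partial_z)^n\Big(h_\pm-\frac{e^{\mp i\pi/4}}{\sqrt{2\pi z}}\Big)\Big|\lesssim z^{-1/2}\jp z^{-1}.
\end{equation}
Put $r'=r_0-\lambda y'$, with $y'$ in the support of $\chi$. For any function $B(\rho)$,
$$\mathcal L(e^{\pm ir'\rho}B)=e^{\pm ir'\rho}\Big(d_\pm-\frac i\kappa(2-a+\rho\partial_\rho)\Big)B,$$
where
$$d_+=1+(1-y'/\kappa)\lambda\rho,\qquad d_-=1-(1+r')\rho/\kappa .$$
We have $d_+\simeq\jp{\lambda\rho}$, because the source lies in $r>1$. The function $d_-$ vanishes at one point, close to $\kappa/2$. Fix $\beta\in C_c^\infty((\frac14,1))$ equal to $1$ near $\frac12$, and set
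$$A_+=r'\chi(y')h_+(r'\rho),\qquad A_-=(1-\beta(\rho/\kappa))\,r'\chi(y')h_-(r'\rho),$$
$$A_0=\beta(\rho/\kappa)\,r'\chi(y')h_-(r'\rho).$$
Then $\hat f=\lambda\int(e^{ir'\rho}A_++e^{-ir'\rho}A_-+e^{-ir'\rho}A_0)F(y')\,dy'$. Define
\begin{equation}\label{B}
B_\pm(\rho,y')=\sum_{n=0}^{19}\Big[\frac i{\kappa d_\pm}(2-a+\rho\partial_\rho)\Big]^n\frac{A_\pm}{d_\pm}.
\end{equation}
On the support of $A_-$ we have $|d_-|\simeq\jp{\rho/\kappa}$. Hence for all $n,l$
\begin{equation}\label{Bbound}
|(\rho\partial_\rho)^n\partial_{y'}^lB_+|\lesssim\frac{\kappa^{-l}}{\jp\rho^{1/2}\jp{\lambda\rho}},\qquad
|(\rho\partial_\rho)^n\partial_{y'}^lB_-|\lesssim\frac{\kappa^{-l}}{\jp\rho^{1/2}\jp{\rho/\kappa}} .
\end{equation}
We introduce
$$\hat q_1=\lambda\sum_\pm\int e^{\pm ir'\rho}B_\pm F(y')\,dy',\qquad\hat f_2=\lambda\int e^{-ir'\rho}A_0F(y')\,dy',$$
and $\hat f_3=\hat f-\mathcal L\hat q_1-\hat f_2$. Two integrations by parts in $y'$ for $\hat q_1$, and the telescoping of the sum \eqref{B} for $\hat f_3$, give
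\begin{equation}\label{q1f3}
|\hat q_1|\lesssim\lambda\jp\rho^{-1/2}\jp{\lambda\rho}^{-3},\qquad|\hat f_3|\lesssim\kappa^{-20}\lambda\jp\rho^{-1/2}\jp{\lambda\rho}^{-20}.
\end{equation}
By uniqueness in \eqref{ode},
\begin{equation}\label{split}
q=q_1+q_2+q_3,\qquad q_2=Gf_2,\quad q_3=Gf_3 .
\end{equation}
Since $\|f_3\|_{H^4}\lesssim\kappa^{-13}$, the bound \eqref{Gbound} with $s=\frac23$ and $s=4$ shows that $q_3$ is $O(\kappa^{-12})$ in $W^{2,6}\cap W^{2,\infty}$. It is negligible in \eqref{inner} and \eqref{outer}.

\smallskip
\noindent{\em Step 2: the radiation $q_2$.} For $0\leq t\leq1$ and $j\leq2$ we claim that
$$|\nabla^je^{-it|D_x|}f_2(x)|\lesssim\lambda\kappa^{1+j}\jp{\kappa(r-1-t)}^{-2}.$$
For $r\geq\frac12$ we split $J_0(r\rho)$ as above in the inversion formula. The phases are $(\pm r-r'-t)\rho$, with $\kappa|r'-1|\lesssim1$. The amplitudes $\rho h_\pm(r\rho)A_0$ are supported in $\rho\simeq\kappa$ and remain bounded under $\rho\partial_\rho$. The claim follows by integration by parts. For $r\leq\frac12$ we use instead
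\begin{equation}\label{circle}
J_0(|x|\rho)=\frac1{2\pi}\int_{S^1}e^{i\rho x\cdot\nu}\,d\nu ,
\end{equation}
and $|x\cdot\nu-r'-t|\geq\frac12$ gives decay faster than any power of $\kappa$.

We insert the claim in \eqref{G} and substitute $\tau=\theta(1+r)$. This gives
$$|\nabla^jq_2(x)|\lesssim\kappa^j(1+r)^{-a}\int_0^\infty\tau^{a-1}\jp{\kappa(\tau-2)}^{-2}d\tau\lesssim\kappa^{j-1}(1+r)^{-a}.$$
As $a$ is close to $\frac12$, the function $(1+r)^{-a}$ is bounded in $L^6(\R^2)$, and $q_2$ satisfies \eqref{outer}. Also $|\partial_y^jq_2|\lesssim\kappa^{-1-j}$, which is admissible in \eqref{inner}.

\smallskip
\noindent{\em Step 3: the main term $q_1$.} For $r\leq\frac12$, formula \eqref{circle}, a dyadic decomposition in $\rho$ and integration by parts give $|\nabla^jq_1|\lesssim\lambda$. For $r\geq\frac12$ we split $J_0(r\rho)$ and obtain four terms. In two of them the phase is $\pm(r+r')\rho$, and the same argument bounds their $j$-th derivatives in $x$ by $C\lambda r^{-1-j}$. All these contributions are admissible in both estimates. In the other two the phase is $\pm(r'-r)\rho=\pm(y-y')\lambda\rho$. Their sum is $\operatorname{Op}(\Sigma)F$, where
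$$\Sigma(\pm\lambda\rho,y,y')=2\pi\rho\,h_\mp(r\rho)B_\pm(\rho,y'),\qquad\rho>0 .$$
A derivative in $y$ produces a factor $O(\lambda/r)=O(\jp y^{-1})$, and $\kappa^{-1}\lesssim\jp{y'}^{-1}$ on the support of $\chi$. By \eqref{Bbound}, Lemma \ref{symbol} applies with $\gamma=0$ and gives
$$|\partial_r^j\operatorname{Op}(\Sigma)F|\lesssim\lambda|r-r_0|^{-1-j},\qquad r\geq\tfrac12 .$$
On $\Omega$ we have $|r-r_0|\gtrsim\kappa^{-1}\jp r$, and \eqref{outer} follows.

Now let $|y|\leq\kappa/2$. Then $\Sigma-\Sigma_0$ is a sum of the following terms.
\begin{itemize}
\item The part $\eta<0$, which is $O(\jp{\kappa\eta}^{-1})$ by \eqref{Bbound}.
\item The terms with $n\geq1$ in $B_+$, which are $O(\kappa^{-1}\jp\eta^{-1})$.
\item The error made in replacing $2\pi\rho\,r'h_-(r\rho)h_+(r'\rho)$ by $\sqrt{r'/r}$, and then by $1$. It is $O(\jp{\kappa^2\eta}^{-1}+\kappa^{-1}\jp\eta^{-1})$ by \eqref{bessel}.
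\item The term
$$\frac{\chi(y')}{d_+}-\frac1{1+\eta}=\frac{y'\chi(y')}\kappa\,\frac{\eta}{d_+(1+\eta)}-\frac{1-\chi(y')}{1+\eta},\qquad\eta>0,$$
which is $O(\kappa^{-1}\jp{y'}\jp\eta^{-1})$.
\end{itemize}
Each of these bounds persists under $\eta\partial_\eta$, $\jp y\partial_y$ and $\jp{y'}\partial_{y'}$, and each is $O(\jp{y'}|\kappa\eta|^{-3/4})$. Lemma \ref{symbol} with $\gamma=\frac34$, applied to $\kappa^{3/4}(\Sigma-\Sigma_0)$, gives \eqref{inner}.
\end{proof}

The two parameters will be fixed by the pairings associated with phase rotation and scaling:
$$\mathcal J_0(f,g)=\Im\int f\bar g\;r\,dy,\qquad\mathcal J_1(f,g)=\Re\int f\,\overline{(a\lambda g-r\partial_yg)}\;r\,dy .$$

\begin{prop}\label{flux}
Let $f=\chi F$ and $q=Gf$. Uniformly for $\|F-F_0\|_Y\leq\delta^{1/4}$,
\begin{align*}
\kappa\,\mathcal J_0(f,q)&=\pi^2\Big(b-\frac1\pi\Big)+o(1),\\
\kappa^2\mathcal J_1(f,q)&=\frac\pi2\Big[k-\frac1\pi+\pi\Big(b-\frac1\pi\Big)^2\Big]+o(1).
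\end{align*}
\end{prop}

\begin{proof}
We may argue along a sequence $\delta\to0$ on which $(k,b)$ converges. Let $I(\rho)$ be the common value of the two sides of \eqref{Ghat}, and let $\Phi=|I|^2$. Differentiating, we get the exact identity
$$\kappa\Im(\hat f\,\bar{\hat q})\,\rho=-\tfrac12\rho^{-1-2\sigma}\Phi'(\rho).$$
Set $M_j=-\frac12\int_0^\infty\rho^{j-1-2\sigma}\Phi'\,d\rho$ for $j=0,1$. By \eqref{ode}, the Fourier transform of $(a+r\partial_r)q$ is $i(\kappa-\rho)\hat q-i\kappa\hat f$. Parseval's formula then gives
\begin{equation}\label{JM}
\kappa\lambda\,\mathcal J_0(f,q)=M_0,\qquad\mathcal J_1(f,q)=M_0-\kappa^{-1}M_1 .
\end{equation}

Write $I=I_1+I_2+I_3$ according to \eqref{split}. By \eqref{q1f3} and \eqref{sigma},
$$|I_1|\lesssim\lambda\rho\min(1,\rho^{1/2})\jp{\lambda\rho}^{-2},\qquad|I_3'|\lesssim\kappa^{-19}\lambda\min(1,\rho^{1/2})\jp{\lambda\rho}^{-19},$$
and $I_3$ vanishes at infinity. Fix $\eta>0$ and $y'$, and take $\rho=\eta/\lambda$. Then $\rho^{1/2}B_-\to0$ and $\rho^{1/2}B_+\to e^{-i\pi/4}(2\pi)^{-1/2}(1+\eta)^{-1}$. Hence \eqref{F0hat} yields
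$$|I_1(\eta/\lambda)|^2\to2\pi\eta^2e^{-\eta}.$$
For the radiation we have
$$I_2(\kappa\xi)=-ib\,\kappa^{\sigma+i\kappa}\int_\xi^\infty e^{i\kappa(\ln\tau-2\tau)}g(\tau)\,d\tau,$$
where
$$g(\tau)=\tau^\sigma(\kappa\tau)^{1/2}\int e^{-ib(1-y'/\kappa)\tau}A_0(\kappa\tau,y')F(y')\,dy' .$$
The functions $g$ are supported in $(\frac14,1)$ and bounded in every $C^n$, and $|g(\frac12)|^2\to\frac1{2\pi}|\int F_0|^2=2\pi$. The phase has its only critical point at $\frac12$, with second derivative $-4$. By van der Corput's lemma and stationary phase,
$$|I_2|\lesssim\kappa^{-1/2},\qquad\kappa|I_2(\kappa\xi)|^2\to\pi^2b^2\,\mathbf 1_{\xi<1/2}\quad\hbox{for }\xi\neq\tfrac12 .$$
Moreover $I_2$ is constant on $[0,\kappa/4]$ and vanishes on $[\kappa,\infty)$. Altogether $\kappa\Phi(0)\to\pi^2b^2$, and:
\begin{itemize}
\item for $\rho\leq\kappa/4$ we have $|\Phi(\rho)-\Phi(0)|\lesssim\kappa^{-5/2}\rho\min(1,\rho^{1/2})$;
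\item for $\rho=\kappa\xi$ with $\frac14\leq\xi\leq1$, the function $\kappa\Phi$ is bounded and tends to $\pi^2b^2\mathbf 1_{\xi<1/2}$ almost everywhere;
\item for $\rho=\eta/\lambda\geq\kappa$ we have $\Phi\lesssim\eta^2\jp\eta^{-4}$ and $\Phi\to2\pi\eta^2e^{-\eta}$.
\end{itemize}
We integrate by parts in $M_j$ and use dominated convergence and \eqref{sigma}:
\begin{align*}
M_0&=\frac{1+2\sigma}2\int_0^\infty\frac{\Phi(0)-\Phi(\rho)}{\rho^{2+2\sigma}}\,d\rho\\
&=\frac1{2\kappa^2}\Big(\pi^2b^2\int_{1/2}^\infty\frac{d\xi}{\xi^2}-2\pi b\int_0^\infty e^{-\eta}d\eta+o(1)\Big)=\frac{\pi^2b^2-\pi b+o(1)}{\kappa^2},\\
M_1&=\frac{\Phi(0)}2-\sigma\int_0^\infty\frac{\Phi(\rho)-\Phi(0)\mathbf 1_{\rho<1}}{\rho^{1+2\sigma}}\,d\rho\\
&=\frac{\Phi(0)}2-\sigma\Big(2\pi\int_0^\infty\eta e^{-\eta}d\eta+o(1)\Big)=\frac{\pi^2b^2-\pi k+o(1)}{2\kappa}.
\end{align*}
It remains to substitute these values in \eqref{JM}.
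\end{proof}

\section{Proof of Theorem \ref{profile}}

We use the rescaled norm $\|w\|_{X_\delta}=\|w(\delta\,\cdot)\|_X$. Let $\mathcal B$ be the set of $(F,w,k,b)\in Y\times X_{rad}\times[\frac1{10},1]^2$ such that
$$\|F-F_0\|_Y\leq\delta^{1/4},\qquad\|w\|_{X_\delta}\leq\delta^{9/10}.$$
To a point of $\mathcal B$ we associate
$$q=G(\chi F),\qquad Q=q+w,\qquad\mathcal E_j=\mathcal J_j\big(\chi F-\chi N(Q),Q\big),\quad j=0,1 .$$
We define $\Gamma(F,w,k,b)=(F^*,w^*,k^*,b^*)$ by
\begin{align*}
F^*&=F_0+\mathcal S\big(\tilde\chi N(Q)-F_0-\mathcal VR(F-F_0)\big),& b^*&=b-\pi^{-2}\kappa\,\mathcal E_0,\\
w^*&=G\big((1-\chi)N(Q)\big),& k^*&=k+\pi(b-b^*)^2-\tfrac2\pi\kappa^2\mathcal E_1 .
\end{align*}
The function $N$ is of class $C^3$. On bounded subsets of $\C$ it satisfies
\begin{equation}\label{N}
|\nabla^nN(z)|\lesssim|z|^{3-n}\ \ (n\leq3),\qquad|\nabla^n(N(z)-z|z|^2)|\lesssim\delta|z|^{11/4-n}\ \ (n\leq2).
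\end{equation}

\begin{lem}\label{selfmap}
Uniformly on $\mathcal B$ we have
$$\|F^*-F_0\|_Y\lesssim\delta^{1/2},\qquad\|w^*\|_{X_\delta}\lesssim\delta,\qquad k^*=\tfrac1\pi+o(1),\qquad b^*=\tfrac1\pi+o(1),$$
and
\begin{equation}\label{close}
\sup_{\R^2}|Q-Q_0(y)|+\sup_{|y|\leq\kappa/2}|\partial_y(Q-Q_0)|\lesssim\delta^{1/4}.
\end{equation}
\end{lem}

\begin{proof}
We begin with $w^*$, and in this paragraph all norms and derivatives refer to the variable $x/\delta$. By \eqref{outer}, for $j\leq2$,
$$\|\nabla^jq\|_{L^\infty(\Omega)}\lesssim\delta,\qquad\|\nabla^jq\|_{L^6(\Omega)}\lesssim\delta^{2/3}.$$
Moreover $\|w\|_{W^{1,6}}+\|w\|_{L^\infty}+\|\nabla^2w\|_{L^2}\lesssim\delta^{9/10}$. The function $1-\chi$ is supported in $\Omega$ and has bounded derivatives. By \eqref{N} and H\"older's inequality,
\begin{align*}
\|(1-\chi)N(Q)\|_{H^2}\lesssim{}&\|Q\|_{W^{1,6}(\Omega)}^3+\|Q\|_{L^6(\Omega)}^2\|\nabla^2q\|_{L^6(\Omega)}\\
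&+\|Q\|_{L^\infty(\Omega)}^2\|\nabla^2w\|_{L^2}\lesssim\delta^2 .
\end{align*}
Then \eqref{Gbound} gives $\|w^*\|_{X_\delta}\lesssim\kappa\delta^2\lesssim\delta$.

Next we use radial symmetry to improve the bound on $w$ near the ring. In the variable $r/\delta$, the set $|y|\leq\kappa/2$ is an interval of length $\simeq1$ at distance $\simeq\delta^{-1}$ from the origin. On this interval the one-dimensional $L^6$ norm of $w$ is $O(\delta^{1/6+9/10})$, and the $L^2$ norm of its second derivative is $O(\delta^{1/2+9/10})$. So its $H^2$ norm is $O(\delta^{16/15})$. In the variable $y$ this gives, on $|y|\leq\kappa/2$,
\begin{equation}\label{w}
|w|+\kappa|\partial_yw|+\kappa^{3/2}\|\partial_y^2w\|_{L^2(|y|\leq\kappa/2)}\lesssim\delta^{16/15}.
\end{equation}

We turn to $F^*$. Write $Q=P+g$ on $|y|\leq\kappa/2$, where $P=RF=Q_0+v$ and $v=R(F-F_0)$. By \eqref{Rbound},
$$|\partial_y^jP|\lesssim\jp y^{-1-j},\qquad|\partial_y^jv|\lesssim\delta^{1/4}\jp y^{-1-j},\qquad j\leq2 .$$
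By \eqref{inner} and \eqref{w},
$$|g|+\jp y|\partial_yg|\lesssim\delta^{3/4}\jp y^{-1/4}\lesssim\jp y^{-1},\qquad\sum_{j\leq2}\|\jp y^j\partial_y^jg\|_{L^2(|y|\leq\kappa/2)}\lesssim\delta^{1/2}.$$
Together with the bounds on $\Omega$, this proves \eqref{close}. The argument of $\mathcal S$ in the definition of $F^*$ equals
$$\tilde\chi\big(N(P+g)-N(P)\big)-(1-\tilde\chi)N(P)+\big(N(P)-P|P|^2\big)+\big(P|P|^2-F_0-\mathcal Vv\big).$$
By \eqref{N}, for $j\leq2$ the $j$-th derivatives of these four terms are bounded, up to a constant, by
$$\jp y^{-2-j}\mathbf 1_{|y|\leq\frac\kappa2}\sum_{l\leq2}\jp y^l|\partial_y^lg|,\quad\jp y^{-3-j}\mathbf 1_{|y|\geq\frac\kappa4},\quad\delta\jp y^{-\frac{11}4-j},\quad\delta^{\frac12}\jp y^{-3-j}$$
respectively. Each term is therefore $O(\delta^{1/2})$ in $Y$.

Finally we compute $\mathcal E_j$. By \eqref{w} we have $\mathcal J_0(\chi F,w)=o(\kappa^{-1})$ and $\mathcal J_1(\chi F,w)=o(\kappa^{-2})$. Clearly $\mathcal J_0(\chi N(Q),Q)=0$. An integration by parts gives
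$$\mathcal J_1(\chi N(Q),Q)=\int\Big[\lambda\Big(a-\frac2{p+1}\Big)r\chi+\frac{r^2\chi'}{p+1}\Big]|Q|^{p+1}dy=O(\kappa^{-3}),$$
because $a-\frac2{p+1}=O(\delta)$ and $|Q|\lesssim\jp y^{-1}$ on the support of $\chi$. Hence $\kappa\mathcal E_0$ and $\kappa^2\mathcal E_1$ have the asymptotics given in Proposition \ref{flux}. This yields $b^*=\frac1\pi+o(1)$, and then $k^*=\frac1\pi+o(1)$.
\end{proof}

\noindent{\em Proof of Theorem \ref{profile}.}
Fix $\delta$ small. By Lemma \ref{selfmap}, $\Gamma$ maps $\mathcal B$ into itself. The set $\mathcal B$ is convex, and it is compact and metrizable for the weak topology.

We check that $\Gamma$ is continuous for this topology. By \eqref{G} and dominated convergence, $G$ depends continuously on $\kappa$ in the operator norm of $X$. So along a weakly convergent sequence in $\mathcal B$ the functions $Q$ converge weakly in $X_{rad}$. They therefore converge locally uniformly, and in $C^1$ on compact annuli away from the origin. It follows that $\mathcal E_0$ and $\mathcal E_1$ converge. The functions $\tilde\chi N(Q)$ and $(1-\chi)N(Q)$ converge locally uniformly and are bounded in $Y$ and in $H^2(\R^2)$ respectively, so they converge weakly in these spaces. This proves continuity.

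By the Schauder--Tychonoff theorem $\Gamma$ has a fixed point. At this point $\mathcal E_0=\mathcal E_1=0$. Applying $1-\mathcal VR$ to the equation for $F-F_0$, we get from Lemma \ref{inverse}
$$F=\tilde\chi N(Q)+c_1Z_1+c_2Z_2$$
with real $c_1,c_2$. Since $\chi=1$ on the supports of $Z_1,Z_2$, we have $\chi F-\chi N(Q)=c_1Z_1+c_2Z_2$. Thus
$$c_1\mathcal J_j(Z_1,Q)+c_2\mathcal J_j(Z_2,Q)=0,\qquad j=0,1 .$$
By \eqref{close}, $\mathcal J_0(Z_l,Q)=(Z_l,e_1)+o(1)$ and $\mathcal J_1(Z_l,Q)=-(Z_l,e_2)+o(1)$. The system is nonsingular for small $\delta$, and so $c_1=c_2=0$. Consequently
$$Q=G(\chi N(Q))+G((1-\chi)N(Q))=GN(Q),$$
which is \eqref{fixed}. The function $W=\kappa^aQ$ is nonzero by \eqref{close}. The asymptotics in the statement follow from \eqref{close} and from $k,b\to\frac1\pi$.
\hfill$\Box$

\section{Proof of Theorem \ref{blowup}}

From now on $p,\kappa,W,m,\mu$ are fixed, and constants may depend on them. If $u$ solves the equation in \eqref{SR}, then $\ell^{a-i\kappa}u(t_0+\ell t,\ell x)$ solves it with parameters $(\ell m,\ell^a\mu)$. Let $\Psi_n(t)$ be the flow in $X_{rad}$ with parameters $(2^{-n}m,2^{-an}\mu)$, and let $\Psi_\infty(t)$ be the flow of \eqref{HW}. We introduce the maps
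$$\mathcal M_n(\psi)(x)=2^{-a+i\kappa}\big(\Psi_n(\tfrac12)\psi\big)(x/2),\qquad n\leq\infty .$$
By \eqref{ustar} we have $\mathcal M_\infty(W)=W$. The dilation in this formula has norm
$$\vartheta=2^{\frac13-a}<1$$
on $X$.

\begin{lem}\label{maps}
For $n$ large, and for $n=\infty$, the flow $\Psi_n$ is defined up to time $\frac12$ on a fixed ball of $X_{rad}$ centered at $W$, and $\mathcal M_n$ is of class $C^1$ there. If $n\to\infty$ and $\psi\to W$, then $\Psi_n(\cdot)\psi\to u_*$ in $\mathcal C([0,\frac12];X)$ and $D\mathcal M_n(\psi)\to\mathcal T:=D\mathcal M_\infty(W)$ in operator norm. Moreover $\|\mathcal M_n(W)-W\|_X\lesssim2^{-an}$.
\end{lem}

\begin{proof}
We use the description of $\dot H^{2/3}$ by first differences and the bound $\|u\|_{L^\infty}+\|\nabla u\|_{L^4}\lesssim\|u\|_X$. They show that $X$ is an algebra, and that
$$\|h(u)\|_X\lesssim\|h\|_{C^2(|z|\leq\|u\|_{L^\infty})}(1+\|u\|_X)\|u\|_X\qquad\hbox{if }h(0)=0 .$$
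Let $h\in C^3$ with $h(0)=0$. Approximating $h$ by polynomials, we see that $u\mapsto h(u)$ is of class $C^1$ on $X$. On bounded sets its derivative is uniformly continuous, and its $C^1$ norm is controlled by the $C^3$ norm of $h$ on a disc.

The function $(\mu,z)\mapsto z(\mu^2+|z|^2)^{(p-1)/2}$ is smooth off the origin and homogeneous of degree $p>3$, hence of class $C^3$. The operator $\sqrt{m^2-\Delta}-|D_x|$ has norm at most $m$ on $X$. So $\Psi_n$ is the flow of $i\partial_tu-|D_x|u=\mathcal N_n(u)$, where on bounded subsets of $X$ the difference $\mathcal N_n-N$ is $O(2^{-an})$ and tends to zero in $C^1$. The lemma follows from Duhamel's formula and Gronwall's inequality.
\end{proof}

The equation has no smoothing effect, but the following compactness property holds. As in the modified energy method of \cite{OV}, the only term of top order is removed by an integration by parts in time.

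\begin{lem}\label{compact}
The essential spectral radius of $\mathcal T$, acting on the complexification of the real space $X_{rad}$, is at most $\vartheta$.
\end{lem}

\begin{proof}
The linearized equation on $[0,\frac12]$ is
$$i\partial_tv-|D_x|v=V_1v+V_2\bar v,\qquad V_1=\tfrac{p+1}2|u_*|^{p-1},\quad V_2=\tfrac{p-1}2|u_*|^{p-3}u_*^2 .$$
Here $V_1$ is real and $V_1,V_2\in\mathcal C([0,\frac12];X\cap L^3)$. Let $v_n$ be solutions with $v_n(0)\rightharpoonup0$ in $X$. We claim that
\begin{equation}\label{isometry}
\|v_n(\tfrac12)\|_X=\|v_n(0)\|_X+o(1).
\end{equation}
The sequence is bounded in $\mathcal C([0,\frac12];X)$ and $v_n(t)\rightharpoonup0$ for each $t$. So $v_n(t)\to0$ in $W^{1,6}_{loc}$ and locally uniformly. We have $V_j,\nabla V_j\in L^3$ and $\Delta V_j\in L^2$. Hence, for each $t$,
$$V_jv_n\to0,\qquad\Delta(V_jv_n)-V_j\Delta v_n\to0\qquad\hbox{in }L^2,$$
and likewise with $\bar v_n$. By interpolation $V_1v_n+V_2\bar v_n\to0$ in $\dot H^{2/3}$. This proves the $\dot H^{2/3}$ part of \eqref{isometry}. For $z_n=\Delta v_n$ we get
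$$\|z_n(\tfrac12)\|_{L^2}^2-\|z_n(0)\|_{L^2}^2=2\Im\iint V_2\bar z_n^2\,dx\,dt+o(1).$$
We can approximate $\bar V_2$ in $L^1_tL^\infty_x$ by functions $\phi\in C_c^\infty((0,\frac12)\times\R^2)$. It is thus enough to show that $\iint\phi z_n^2\to0$.

Let $\Lambda=1+|D_x|$. Then $i\partial_tz_n=\Lambda z_n+f_n$, where $z_n(t)$ and $f_n(t)$ are uniformly bounded in $L^2$ and tend weakly to zero. So $\Lambda^{-1}z_n(t)$ and $\Lambda^{-1}f_n(t)$ tend to zero in $L^2_{loc}$, and
$$0=\int_0^{1/2}i\frac d{dt}\Big(\int\phi\,z_n\,\Lambda^{-1}z_n\,dx\Big)dt=2\iint\phi z_n^2+\iint z_n\,[\Lambda,\phi]\Lambda^{-1}z_n+o(1).$$
The operator $[\Lambda,\phi]\Lambda^{-1}$ is compact on $L^2$. Indeed, in Fourier variables its kernel is bounded by $C\jp{\xi-\xi'}^{-3}\jp{\xi'}^{-1}$. The part with $|\xi'|\leq K$ is Hilbert--Schmidt, and the rest has norm $O(1/K)$. So the last integral tends to zero, and \eqref{isometry} follows.

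We have shown that $\limsup\|\mathcal T\psi_n\|_X\leq\vartheta\limsup\|\psi_n\|_X$ whenever $\psi_n\rightharpoonup0$. Let $P_n$ be finite rank orthogonal projections increasing to the identity. Then $\limsup\|\mathcal T(1-P_n)\|\leq\vartheta$, which proves the lemma.
\end{proof}

\noindent{\em Proof of Theorem \ref{blowup}.}
By Lemma \ref{compact} we can fix $\gamma\in(\vartheta,1)$ such that $\mathcal T$ has no spectrum on the circle $|z|=\gamma$. The spectral projection $P_u$ on $|z|>\gamma$ is real and has finite rank. Radial test functions are dense in $X_{rad}$. So there is a finite-dimensional real space $\mathcal Z$ of radial $C_c^\infty$ functions which $P_u$ maps bijectively onto its range.

For a sequence $v=(v_n)_{n\geq0}$ in $X_{rad}$ put $\|v\|_*=\sup_n\gamma^{-n}\|v_n\|_X$. Given $\zeta\in X_{rad}$ and a sequence $h$ with $\|h\|_*<\infty$, the problem
$$v_{n+1}=\mathcal Tv_n+h_n,\qquad v_0\in\zeta+\mathcal Z,$$
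has a solution, linear in $(\zeta,h)$, with $\|v\|_*\leq C_0(\|\zeta\|_X+\|h\|_*)$. Indeed we set
$$P_uv_n=-\sum_{j\geq n}\mathcal T^{n-1-j}P_uh_j .$$
This determines $v_0$ in $\zeta+\mathcal Z$, and $(1-P_u)v_n$ is then found by forward iteration. The bound follows from the spectral gap at $\gamma$.

Let $g_n(v)=\mathcal M_n(W+v)-W-\mathcal Tv$. By Lemma \ref{maps} there is $\varrho>0$ such that, for all large $n$, the map $g_n$ has Lipschitz constant at most $1/(2C_0)$ on the ball $\|v\|_X\leq\varrho$. Fix a radial $\psi\in C_c^\infty$ with $\|\psi-W\|_X\leq\varrho/(4C_0)$. Since $2^{-a}<\gamma$, for all large $n_0$ we have
$$\sup_{n\geq0}\gamma^{-n}\|g_{n_0+n}(0)\|_X\leq\varrho/(4C_0).$$
We apply the contraction principle on $\|v\|_*\leq\varrho$, with $\zeta=\psi-W$ and $h_n=g_{n_0+n}(v_n)$. It gives a sequence such that
$$W+v_{n+1}=\mathcal M_{n_0+n}(W+v_n),\qquad\|v_n\|_X\leq\varrho\gamma^n,\qquad W+v_0\in\psi+\mathcal Z .$$

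Set $T=2^{-n_0}$ and
$$\varphi(x)=T^{-a+i\kappa}(W+v_0)(x/T).$$
This is a radial function in $C_c^\infty$. By induction on $n$, the solution $u$ of \eqref{SR} exists in $X$ on $[0,T)$, and with $\ell=2^{-n_0-n}$ it satisfies
$$\ell^{a-i\kappa}u(T-\ell+\ell\tau,\ell\,\cdot)=\Psi_{n_0+n}(\tau)(W+v_n),\qquad0\leq\tau\leq\tfrac12 .$$
By Lemma \ref{maps} the right-hand side tends to $u_*(\tau)$ in $X$, uniformly in $\tau$. This is \eqref{conv}. The solution is bounded in $L^\infty$ on compact subintervals of $[0,T)$, so by uniqueness in $X$ it coincides there with the $H^2$ solution. Since $W\neq0$, it is unbounded as $t\uparrow T$. Hence $T_{max}=T$.

Finally, as $n_0\to\infty$ the function $W+v_0$ stays in a bounded subset of the fixed finite-dimensional affine space $\psi+\mathcal Z$. By scaling,
$$\|\varphi\|_{H^{1/2}}^2+\|\varphi\|_{L^{p+1}}^{p+1}\lesssim T^{1-2a}.$$
As $a<\frac12$, we conclude by taking $n_0$ large.
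\hfill$\Box$

\end{document}
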